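\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pmo}{\{\pm1\}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\UPP}{\mathsf{UPP}}
\newcommand{\Ind}{\mathrm{Ind}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\srank}{srank}

\title{Higher Moments and Sign-Rank Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Boolean function of low threshold degree gives a communication matrix of low
sign-rank when it is composed with a small gadget. The converse has been known
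only for functions that have a \emph{smooth} dual polynomial (Razborov and
Sherstov, SICOMP 2010).

We prove the converse for every total or partial function. If $f$ has $n$
variables and threshold degree $d$, then its pattern matrix with tables of
length $O((n/d)^2)$ has sign-rank $2^{\Omega(d)}$. This gives a tight
query-to-communication lifting theorem for unbounded-error protocols, with an
index gadget of size $n^{2+\varepsilon}$. The proofs use the method of moments
and need only bounded independence from the gadget, resembling the approach of
Cavalar, Fabris, Mukhopadhyay, Srinivasan and Yehudayoff (2026) to sunflower
lemmas.

As an application, we show that the communication class $\UPP^{cc}$ is not
closed under intersection. We give an explicit problem $F$ on $N$-bit inputs
with unbounded-error complexity $O(\log N)$ such that $F\wedge F$ has complexity
$\Omega(N)$. The previous bound, due to Bun, Mande and Thaler (ICALP 2019), was
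$\Omega(\log^2 N)$. We also show that intersections of two halfspaces on the
$N$-cube have dimension complexity $2^{\Omega(N)}$. Both lower bounds are
optimal up to the hidden constants.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and Results}

A theorem of Forster~\cite{For02} says that an $N\times N$ Hadamard matrix keeps
rank at least $\sqrt N$ under any change of its entries that preserves their
signs. In general, the \emph{sign-rank} $\srank(A)$ of a matrix $A$ with entries
$\pm1$ is the least rank of a real matrix whose entries are nonzero and have the
same signs. We allow $A$ to have undefined entries, which impose no constraint.
Sign-rank appears in the geometry of set systems~\cite{AFR85}, in lower bounds
for threshold circuits~\cite{FKL01}, and in learning theory~\cite{BES02}. Paturi
and Simon~\cite{PS86} showed that it characterizes private-coin protocols that
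are correct with any probability greater than $1/2$. Writing $\UPP(A)$ for the
least cost of such a protocol,
\begin{equation}\label{eq:PS}
  \UPP(A)=\log_2\srank(A)\pm O(1).
\end{equation}

The corresponding measure for polynomials is the \emph{threshold degree}. For
$f:D\to\pmo$ with $D\subseteq\pmo^n$, the threshold degree $\deg_\pm(f)$ is the
least degree of a real polynomial $P$ with $f(z)P(z)>0$ for all $z\in D$.
Threshold degree is much better understood than sign-rank, so one would like a
\emph{lifting theorem} that transfers lower bounds from the first measure to the
second. Such theorems exist for deterministic protocols~\cite{RM99}, for
bounded-error protocols~\cite{GPW17}, and for several other models
(see~\cite{Wat26} for recent references).

For sign-rank, the standard tool is due to Sherstov~\cite{She11b} and to
Razborov and Sherstov~\cite{RS10}. It requires the dual polynomial that
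certifies the degree bound to be \emph{smooth}, which means that its absolute
value is not much below its average on almost all inputs. Smooth dual
polynomials have been built one function at a time, often with considerable
work~\cite{RS10,BT16,BCHTV17,SW19,BMT21}. To our knowledge, it has been open
whether large threshold degree alone suffices; see~\cite{BMT21,BT22} for
background.

\paragraph{Lifting threshold degree to sign-rank.}
A \emph{table} is a vector in $\pmo^m$. A random table is \emph{$t$-wise
independent} if any set of at most $t$ of its entries is uniformly distributed.
We say the same of a nonempty multiset $\cY$ of tables if a uniform element of
$\cY$ has this property. For tables $y=(y_1,\dots,y_n)$ and pointers
$c\in[m]^n$, let $y[c]:=(y_1(c_1),\dots,y_n(c_n))$. The \emph{pattern matrix}
$A_{f,\cY}$ has rows $(c,b)\in[m]^n\times\pmo^n$, columns $y\in\cY^n$, and
entries
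\[
  A_{f,\cY}((c,b),y):=f(b\cdot y[c]),
\]
where the product is coordinatewise. For $\cY=\pmo^m$ this is Sherstov's pattern
matrix~\cite{She11a}, and we denote it by $A_{f,m}$. Our main result removes the
smoothness assumption.

\begin{theorem}\label{thm:main}
Let $f$ be a total or partial function on $\pmo^n$ with $\deg_\pm(f)=d\ge1$. Let
$m\ge169$, and let $\cY=\pmo^m$ or, more generally, let $\cY$ be $13\sqrt m$-wise
independent. Then
\[
  \frac12\left(\frac{md^2}{8n^2}\right)^{d/5}\le\srank(A_{f,\cY})\le(nm+1)^d.
\]
\end{theorem}

Thus tables of length $m\ge256(n/d)^2$ give sign-rank at least $2^{d-1}$, and
tables of constant length suffice when $d=\Omega(n)$. The theorem also gives a
lifting theorem of the usual form, for the index gadget
$\Ind_m:[m]\times\pmo^m\to\pmo$ defined by $\Ind_m(x,y):=y(x)$.

\begin{corollary}\label{cor:index}
Fix $\varepsilon>0$. For all large enough $n$, all $m\ge n^{2+\varepsilon}$, and
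every nonconstant total or partial function $f$ on $\pmo^n$,
\[
  \UPP(f\circ\Ind_m^n)=\Theta(\deg_\pm(f)\cdot\log m).
\]
\end{corollary}

When the degree is high, a second and shorter argument gives a better exponent
and needs far less independence.

\begin{theorem}\label{thm:pwise}
Let $f$ be a total or partial function on $\pmo^n$ with $\deg_\pm(f)=d\ge1$. If
$p\ge2$ is even and $\cY$ is $p$-wise independent, then
\[
  \srank(A_{f,\cY})\ge\frac{m^{d-2n/p}}{2\,(2p)^n}.
\]
\end{theorem}

Taking $p=2\lceil\log_2m\rceil$ and comparing with the upper bound in
Theorem~\ref{thm:main}, we see that threshold degree is exactly the growth
exponent of sign-rank: $\log\srank(A_{f,m})/\log m$ tends to $\deg_\pm(f)$ as
$m\to\infty$.

\paragraph{Intersections of halfspaces.}
The class $\UPP^{cc}$, introduced by Babai, Frankl and Simon~\cite{BFS86},
consists of the problems with unbounded-error protocols of polylogarithmic cost.
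It is a communication analogue of $\mathsf{PP}$, which is closed under
intersection by a theorem of Beigel, Reingold and Spielman~\cite{BRS95}. Whether
$\UPP^{cc}$ has the same closure property is a basic open question about this
class~\cite{GPW18,BMT21}.

Write $F\wedge F$ for the conjunction of two copies of $F$ on disjoint inputs.
The closest earlier work is by Bun, Mande and Thaler~\cite{BMT21}, who found a
problem with $\UPP(F)=O(\log N)$ and $\UPP(F\wedge F)=\Theta(\log^2N)$. That gap
is too small to leave the class. For threshold degree, Sherstov~\cite{She13,She21}
had obtained the largest possible gap, but his bound was not known to transfer to
sign-rank. Either of our theorems transfers it.

\begin{theorem}\label{thm:inter}
There is a polynomial-time computable sequence of total functions
$F_N:\{0,1\}^N\times\{0,1\}^N\to\pmo$ with the following properties.
\begin{enumerate}
\item (Upper bound) $\srank(F_N)\le N+1$, so $\UPP(F_N)\le\log_2N+O(1)$.
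\item (Lower bound) $\srank(F_N\wedge F_N)\ge2^{\Omega(N)}$, so
  $\UPP(F_N\wedge F_N)=\Omega(N)$.
\end{enumerate}
In particular, $\UPP^{cc}$ is not closed under intersection.
\end{theorem}

The \emph{dimension complexity} of a class of Boolean functions is the sign-rank
of the matrix whose rows are their truth tables. It is the least number of real
features over which every function in the class is a homogeneous halfspace. The
best lower bound we know of for intersections of two halfspaces on $N$ bits is
$N^{\Omega(\log N)}$~\cite{BMT21}. We show that no choice of features does much
better than the trivial $2^N$.

\begin{corollary}\label{cor:dim}
The class of intersections of two halfspaces on $\pmo^N$ has dimension
complexity $2^{\Omega(N)}$.
\end{corollary}

\subsection{Challenges and Proof Ideas}

A matrix of low rank can have entries of very different magnitudes. In
particular, it can be tiny exactly where a dual polynomial puts its mass.
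Smoothness rules this out, and without it the usual correlation estimates say
nothing. We replace the correlation estimate by an exact statement about
dimension, and then use moments to exploit it.

\paragraph{Reduction to parity.}
Let $H$ be the matrix with entries $\chi_y(c):=\prod_iy_i(c_i)$. It has $m^n$
rows. Suppose that $A_{f,\cY}$ has sign-rank $s$. We sum its sign representation
over $b$ against a dual polynomial and multiply the result entrywise by $H$. This
produces a sign representation of $H$ of rank at most
$s\sum_{k\ge d}\binom nk m^{n-k}$. The idea that multiplying by parity turns a
degree bound into a drop in rank comes from the lower bounds for monotone span
programs in~\cite{RPRC16,PR17}, and is related to the voting polynomial argument
of~\cite{ABFR94}.

The rank drops by a factor of about $m^d$, so we need to know that the sign-rank
of $H$ is close to $m^n$. Forster's theorem gives only $m^{n/2}$, which is of no
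use when $d\le n/2$.

\paragraph{Passing the square root via the method of moments.}
Cavalar, Fabris, Mukhopadhyay, Srinivasan and Yehudayoff~\cite{CFMSY26} recently
proved a robust sunflower lemma for locally independent distributions. They
apply Markov's inequality to a high moment, expand that moment over tuples of
sets, and group the tuples by their intersection patterns. Each term involves few
coordinates, so local independence is enough.

We also use a high moment, in place of the spectral step in Forster's proof, which is a
second-moment computation. After rescaling the rows, we project a random column
of $H$ onto the column space of a sign representation. If that space is small, a
$p$-th moment bound shows that \emph{all} coordinates of the projection are less
than $1$ in absolute value, which is impossible. The moment inequality we need is
a form of Bonami's~\cite{Bon70}; the point is its use here. This gives
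$\srank(H)\ge m^{n-2n/p}/(2p^n)$, and Theorem~\ref{thm:pwise} follows.

\paragraph{A spread lemma for subspaces.}
The last bound loses a factor $p$ in each of the $n$ coordinates, which is too
much when $d\ll n$. We could return to the second moment, with no such loss, if
the columns of our representation of $H$ had comparable $L^1$ and $L^2$ norms.
These columns are built from the entries of the original representation on sets
of the form $\{(c,y[c]):c\in[m]^n\}$. Such a set has density only $2^{-n}$, and
Forster's rescaling gives no control over it.

A spread lemma, such as the one in~\cite{CFMSY26}, says that a random set is
unlikely to miss a well-spread family. We prove an analogue for subspaces. After
one rescaling, \emph{every} function in an $s$-dimensional space remains spread
out on a random set of the above form, up to a factor polynomial in $s$. The
proof is again a moment computation under local independence, this time for
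leverage scores in small random boxes.

\subsection{Conclusions and Open Problems}

\paragraph{Smaller gadgets.}
Our tables have constant length only when $d=\Omega(n)$. The reduction to parity
gives no drop in rank when $m$ is much smaller than $n/d$, so the general case
seems to need another idea.

\begin{question}
Is there a constant $m$ such that $\srank(A_{f,m})\ge2^{\Omega(\deg_\pm(f))}$ for
every $f$?
\end{question}

\paragraph{Constant sign-rank.}
Theorem~\ref{thm:inter} shows that the conjunction of two matrices of sign-rank
$r$ can have sign-rank $2^{\Omega(r)}$. It does not settle the following question
from~\cite{HHPTZ22}.

\begin{question}
Is the sign-rank of the conjunction of two matrices of sign-rank $r$ bounded by
any function of $r$?
\end{question}

\subsection{Organization of the Paper}

Section~\ref{sec:moments} bounds the sign-rank of $H$ and deduces
Theorem~\ref{thm:pwise}. Section~\ref{sec:lifting} proves Theorem~\ref{thm:main}
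from the spread lemma for subspaces and derives the applications.
Section~\ref{sec:spread} proves that lemma. Appendix~\ref{app:scaling} contains
the proof of a rescaling lemma used in both arguments.

\section{Sign-Rank Bounds via the Method of Moments}\label{sec:moments}

This section proves Theorem~\ref{thm:pwise}. For $z\in\pmo^n$ and
$S\subseteq[n]$ we write $z_S:=\prod_{i\in S}z_i$. Norms and inner products of
functions on $[m]^n$ are taken under the uniform distribution, so
$\|g\|_r^r=\E_c|g(c)|^r$ and $\langle g,h\rangle=\E_c g(c)h(c)$.

\begin{definition}
An \emph{$s$-dimensional representation} of a sign matrix $A$ with rows $X$ and
columns $Y$ is a pair of maps $a:X\to\R^s$ and $v:Y\to\R^s$ such that
$A(x,y)\,a(x)^\top v(y)>0$ whenever $A(x,y)$ is defined. The map $a$ is in
\emph{general position} if any $s$ of the vectors $a(x)$ are linearly
independent. A \emph{rescaling} of $a$ multiplies each $a(x)$ by its own positive
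number.
\end{definition}

The sign-rank is the least dimension of a representation. The inequalities are
strict, so a small perturbation puts $a$ in general position. Rescaling preserves
both the representation and general position.

\begin{definition}
Let $a:X\to\R^s$ be in general position and let $Q\subseteq X$ have size at least
$s$. The \emph{leverage} of $x\in Q$ is
\[
  \ell_Q(x):=a(x)^\top\Gamma_Q^{-1}a(x)>0,
  \qquad\text{where}\qquad
  \Gamma_Q:=\E_{x'\in Q}a(x')a(x')^\top.
\]
\end{definition}

By the Cauchy--Schwarz inequality, every $v\in\R^s$ satisfies
\begin{equation}\label{eq:lev}
  (a(x)^\top v)^2\le\ell_Q(x)\cdot\E_{x'\in Q}(a(x')^\top v)^2.
\end{equation}
The next lemma is an averaged version of the rescaling theorem of
Barthe~\cite{Bar98} and Forster~\cite{For02}, which is the case $Q=X$. We prove it
in Appendix~\ref{app:scaling}.

\begin{lemma}[Rescaling]\label{lem:scaling}
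Let $X$ be finite and let $a:X\to\R^s$ be in general position. Let $Q$ be a random
subset of $X$ of a fixed size $L\ge s$ such that $\Pr[x\in Q]$ is the same for all
$x$. Then $a$ has a rescaling under which $\E[\ell_Q(x)\mid x\in Q]\le2s$ for
every $x\in X$.
\end{lemma}

For a multiset $\cY$ of tables, let $H_\cY$ be the matrix with rows $c\in[m]^n$,
columns $y\in\cY^n$, and entries $\chi_y(c)=\prod_{i=1}^ny_i(c_i)$. The central
estimate of this section is the following.

\begin{theorem}[Sign-rank of parity]\label{thm:parity}
If $p\ge2$ is even and $\cY$ is $p$-wise independent, then
\[
  \srank(H_\cY)\ge\frac{m^{n-2n/p}}{2p^n}.
\]
\end{theorem}

\subsection{Proof Idea}

Let $\Pi$ be the orthogonal projection onto the column space of a representation
of $H_\cY$. That space contains a vector with the signs of $\chi_y$, and this
forces $\|\Pi\chi_y\|_\infty\ge1$ for every $y$. We bound the same quantity from
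above in two steps.
\begin{enumerate}
\item Rescale the representation so that all rows of $\Pi$ are short.
\item Bound the $p$-th moment of each coordinate of $\Pi\chi_y$ in terms of the
  length of the corresponding row, and sum over the coordinates.
\end{enumerate}
The sum over $m^n$ coordinates costs only a factor $m^{2n/p}$ in the final bound.

\subsection{Proof of Theorem~\ref{thm:parity}}

We start with the moment bound. It is Bonami's inequality~\cite{Bon70} for
block-multilinear forms. We give a proof by intersection patterns, in the style
of~\cite{CFMSY26}, to show how much independence is used.

\begin{lemma}[Moment bound]\label{lem:moment}
Let $p\ge2$ be even, let $\cY$ be $p$-wise independent, and let $y$ be uniform in
$\cY^n$. For every $\kappa:[m]^n\to\R$,
\[
  \E_y\Big(\sum_c\kappa(c)\chi_y(c)\Big)^p
  \le p^{pn/2}\Big(\sum_c\kappa(c)^2\Big)^{p/2}.
\]
\end{lemma}

\begin{proof}
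Expand the power as a sum over tuples $(c^1,\dots,c^p)$. The product
$\prod_t\chi_y(c^t)$ involves at most $p$ entries of each table. Its expectation
is therefore $1$ if, for every $i$, each symbol occurs an even number of times
among $c^1_i,\dots,c^p_i$, and it is $0$ otherwise.

Call a sequence $\pi=(\pi_1,\dots,\pi_n)$ of perfect matchings of $[p]$ a
\emph{pattern}. A tuple is \emph{consistent} with $\pi$ if $c^t_i=c^{t'}_i$
whenever $\{t,t'\}\in\pi_i$. Every tuple with nonzero expectation is consistent
with some pattern, and there are at most $p^{pn/2}$ patterns. It remains to show
that for each $\pi$,
\[
  \sum_{(c^1,\dots,c^p)\text{ consistent with }\pi}\ \prod_{t=1}^p|\kappa(c^t)|
  \le\Big(\sum_c\kappa(c)^2\Big)^{p/2}.
\]
The left side has one summation variable for each edge of each $\pi_i$, and that
variable occurs in exactly two of the $p$ factors. Sum over one variable and apply
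Cauchy--Schwarz. This replaces each of the two factors by its Euclidean norm along
that variable, and it leaves the sum of the squared entries of each factor
unchanged. Once all variables are eliminated, each factor has become
$(\sum_c\kappa(c)^2)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
Let $r:=\srank(H_\cY)\le m^n$. Take an $r$-dimensional representation $(a,v)$ with
$a$ in general position, and apply Lemma~\ref{lem:scaling} with $Q=[m]^n$. Let
$\Pi$ be the matrix of the orthogonal projection onto the space of functions
$c\mapsto a(c)^\top w$, where $w\in\R^r$. Its entries are
$\Pi(c,c')=m^{-n}a(c)^\top\Gamma_Q^{-1}a(c')$. Hence, for every $c$,
\[
  \sum_{c'}\Pi(c,c')^2=\Pi(c,c)=\frac{\ell_Q(c)}{m^n}\le\frac{2r}{m^n}.
\]
Fix $y$ and put $u(c):=a(c)^\top v(y)$. Then $\Pi u=u$, and $u$ has the signs of
$\chi_y$. So
\[
  0<\|u\|_1=\langle u,\chi_y\rangle=\langle u,\Pi\chi_y\rangle
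  \le\|u\|_1\|\Pi\chi_y\|_\infty,
\]
which gives $\|\Pi\chi_y\|_\infty\ge1$. Applying Lemma~\ref{lem:moment} to each row
of $\Pi$, we get
\[
  1\le\E_y\sum_c(\Pi\chi_y)(c)^p\le m^n\,p^{pn/2}\left(\frac{2r}{m^n}\right)^{p/2}.
\]
Raising both sides to the power $2/p$ proves the theorem.
\end{proof}

\subsection{Sign-Rank Bounds for Pattern Matrices}

We recall the dual description of threshold degree, with a bound on the support
that we will need in Section~\ref{sec:lifting}.

\begin{lemma}[Dual polynomial]\label{lem:dual}
Let $f:D\to\pmo$ have threshold degree $d\ge1$. There are a nonempty set
$Z\subseteq D$ with $|Z|\le(en/d)^d$ and a function $\psi:Z\to\R$ such that
$f(z)\psi(z)>0$ for all $z\in Z$, and $\sum_{z\in Z}\psi(z)z_S=0$ whenever
$|S|<d$.
\end{lemma}

\begin{proof}
Consider the vectors $(f(z)z_S)_{|S|<d}$ for $z\in D$. Their convex hull contains
the origin, since a separating functional would be a polynomial of degree less
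than $d$ with the signs of $f$. By Carath\'eodory's theorem, the origin is a convex
combination, with positive weights, of at most
$1+\sum_{k<d}\binom nk\le(en/d)^d$ of these vectors. Let $\psi(z)$ be $f(z)$ times
the weight of $z$.
\end{proof}

\begin{lemma}[Reduction to parity]\label{lem:twist}
Let $f,d,Z,\psi$ be as in Lemma~\ref{lem:dual}, and let $(a,v)$ be an
$s$-dimensional representation of $A_{f,\cY}$. For $y\in\cY^n$ and $c\in[m]^n$,
define
\begin{equation}\label{eq:Phi}
  \Phi_y(c):=\sum_{z\in Z}|\psi(z)|\cdot\big|a(c,z\cdot y[c])^\top v(y)\big|.
\end{equation}
Then $\Phi_y(c)>0$ for all $y$ and $c$. Moreover, there is a subspace
$U\subseteq\R^{[m]^n}$ that contains the pointwise product $\chi_y\Phi_y$ for every
$y\in\cY^n$ and satisfies
\[
  \dim U\le s\sum_{k=d}^n\binom nk m^{n-k}.
\]
\end{lemma}

\begin{proof}
The entry of $A_{f,\cY}$ in row $(c,z\cdot y[c])$ and column $y$ is $f(z)$. So for
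$z\in Z$, the number $a(c,z\cdot y[c])^\top v(y)$ is nonzero and has the sign of
$\psi(z)$. This proves positivity, and it lets us drop the absolute values
in~\eqref{eq:Phi}.

Take the Fourier expansion $a(c,b)=\sum_{S\subseteq[n]}b_S\,\hat a_S(c)$, where
$\hat a_S(c)\in\R^s$. Put $\psi_S:=\sum_{z\in Z}\psi(z)z_S$, which is zero for
$|S|<d$. Then
\[
  \Phi_y(c)=\sum_{|S|\ge d}\psi_S\cdot y[c]_S\cdot\hat a_S(c)^\top v(y).
\]
Since $\chi_y(c)\cdot y[c]_S=y[c]_{[n]\setminus S}$, it follows that
\[
  \chi_y(c)\Phi_y(c)
  =\sum_{|S|\ge d}\psi_S\cdot y[c]_{[n]\setminus S}\cdot\hat a_S(c)^\top v(y).
\]
Let $U_S$ be the span of all products of one of the $s$ coordinates of $\hat a_S$
with a function of $(c_i)_{i\notin S}$. This space does not depend on $y$, has
dimension at most $s\,m^{n-|S|}$, and contains the term indexed by $S$. Take
$U:=\sum_{|S|\ge d}U_S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pwise}]
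Let $s:=\srank(A_{f,\cY})$. By Lemma~\ref{lem:twist}, the matrix with columns
$\chi_y\Phi_y$ has the signs of $H_\cY$ and rank at most $s\,2^nm^{n-d}$.
Theorem~\ref{thm:parity} gives $s\,2^nm^{n-d}\ge m^{n-2n/p}/(2p^n)$, as required.
\end{proof}

\section{Lifting and Separations for Unbounded-Error Communication}
\label{sec:lifting}

We now treat arbitrary degrees. Section~\ref{sec:mainproof} proves
Theorem~\ref{thm:main}, Section~\ref{sec:index} passes to the index gadget, and
Section~\ref{sec:inter} deals with intersections.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:mainproof}

The additional ingredient is the following lemma, proved in
Section~\ref{sec:spread}. For $a:[m]^n\times\pmo^n\to\R^s$, a tuple of tables $y$,
and $w\in\R^s$, define a function on $[m]^n$ by
\[
  g_{y,w}(c):=a(c,y[c])^\top w.
\]

\begin{lemma}[Spread lemma for subspaces]\label{lem:spread}
Let $m\ge169$ and $1\le s\le m^{n/2}$, and let $a:[m]^n\times\pmo^n\to\R^s$ be in
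general position. There are a rescaling of $a$ and a function
$K:(\pmo^m)^n\to\R_{>0}$ for which the following hold.
\begin{enumerate}
\item For every $y$ and every $w\in\R^s$, we have
  $\|g_{y,w}\|_2^2\le K(y)\,\|g_{y,w}\|_1^2$.
\item If the tables $y_1,\dots,y_n$ are independent and each of them is
  $13\sqrt m$-wise independent, then $\E_yK(y)\le16s^4$.
\end{enumerate}
\end{lemma}

Note that $K(y)$ does not depend on $w$, so we may choose $w$ after seeing $y$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the upper bound, let $P$ be a polynomial of degree $d$ with the signs of $f$.
Each row of the matrix $P(b\cdot y[c])$ is a polynomial of degree at most $d$ in the
$nm$ entries of $y$. So this matrix has rank at most $(nm+1)^d$.

For the lower bound, let $s:=\srank(A_{f,\cY})\ge1$. We may assume that
$s\le m^{n/2}$ and $m\ge n/d$, as the bound is immediate otherwise. Take an
$s$-dimensional representation $(a,v)$ with $a$ in general position, and rescale it
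by Lemma~\ref{lem:spread}. Apply Lemma~\ref{lem:twist} to the rescaled
representation to obtain $\Phi_y$ and $U$. From now on, $y$ is uniform in $\cY^n$.

\emph{The function $\Phi_y$ is spread out.}
For $z\in\pmo^n$, let $y^z:=(z_1y_1,\dots,z_ny_n)$. Then $y^z[c]=z\cdot y[c]$, and so
\[
  \Phi_y=\sum_{z\in Z}|\psi(z)|\cdot|g_{y^z,v(y)}|.
\]
Put $K^*(y):=\sum_{z\in Z}K(y^z)$. The summands of $\Phi_y$ are nonnegative, so their
$L^1$ norms add up to $\|\Phi_y\|_1$. The triangle inequality and item~1 of
Lemma~\ref{lem:spread} give
\begin{equation}\label{eq:flat}
  \|\Phi_y\|_2\le\sqrt{K^*(y)}\;\|\Phi_y\|_1.
\end{equation}
For each fixed $z$, the tables of $y^z$ satisfy the hypothesis of item~2. Therefore
\begin{equation}\label{eq:Kstar}
  \E_yK^*(y)\le16s^4|Z|\le16s^4(en/d)^d.
\end{equation}

\emph{The projection of $\chi_y$ onto $U$ is short.}
Let $\Pi$ be the orthogonal projection onto $U$. Pairwise independence gives
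$\E_y\chi_y(c)\chi_y(c')=0$ for $c\ne c'$. Hence
$\E_y\|\Pi\chi_y\|_2^2=\dim U/m^n$. With $\tau:=dm/n\ge1$, we obtain
\begin{equation}\label{eq:proj}
  \E_y\|\Pi\chi_y\|_2^2
  \le s\sum_{k\ge d}\binom nk m^{-k}
  \le s\,\tau^{-d}\Big(1+\frac\tau m\Big)^n
  \le s\Big(\frac{en}{dm}\Big)^d.
\end{equation}

\emph{Combining the bounds.}
Since $\Phi_y>0$ and $\chi_y\Phi_y\in U$,
\[
  \|\Phi_y\|_1=\langle\chi_y\Phi_y,\chi_y\rangle
  =\langle\chi_y\Phi_y,\Pi\chi_y\rangle\le\|\Phi_y\|_2\,\|\Pi\chi_y\|_2.
\]
By~\eqref{eq:flat}, every $y$ satisfies $1\le\sqrt{K^*(y)}\,\|\Pi\chi_y\|_2$. Take
expectations, apply Cauchy--Schwarz, and use~\eqref{eq:Kstar} and~\eqref{eq:proj}:
\[
  1\le\E_yK^*(y)\cdot\E_y\|\Pi\chi_y\|_2^2
  \le16s^5\left(\frac{e^2n^2}{d^2m}\right)^d.
\]
The theorem follows because $e^2<8$ and $16^{1/5}<2$.
\end{proof}

\subsection{The Index Gadget}\label{sec:index}

\begin{proof}[Proof of Corollary~\ref{cor:index}]
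Let $d:=\deg_\pm(f)\ge1$. The upper-bound argument above also gives
$\srank(f\circ\Ind_m^n)\le(nm+1)^d$.

Let $m':=\lfloor m/2\rfloor$. Restrict each table of $\Ind_m$ to begin with
$(y_i,-y_i)$ for some $y_i\in\pmo^{m'}$. A pointer into this part of the table is a
pair $(c_i,b_i)$, and the gadget returns $b_iy_i(c_i)$. So $A_{f,m'}$ is a submatrix
of $f\circ\Ind_m^n$. Since $m'/(8n^2)\ge m^{\varepsilon/(2+\varepsilon)}/24$,
Theorem~\ref{thm:main} shows that its sign-rank is $m^{\Omega(d)}$ for large $n$.
Both bounds pass to $\UPP$ by~\eqref{eq:PS}.
\end{proof}

\subsection{Intersections of Two Halfspaces}\label{sec:inter}

A \emph{halfspace} is a Boolean function of threshold degree at most $1$. We use the
following result. Existence was proved in~\cite{She13}, and the explicit construction
is from~\cite{She21}.

\begin{theorem}[Sherstov]\label{thm:sherstov}
There is an algorithm that, given $n$, runs in time polynomial in $n$ and outputs a
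halfspace $h_n$ on $n$ bits such that the function
$(h_n\wedge h_n)(z,z'):=h_n(z)\wedge h_n(z')$ has threshold degree $\Omega(n)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:inter}]
Fix a constant $0<\gamma\le1$ such that $d_n:=\deg_\pm(h_n\wedge h_n)\ge\gamma\cdot2n$
for all large $n$. Fix a power of two $m\ge256/\gamma^2$, and let
$n:=\lfloor N/m\rfloor$. The rows of $A_{h_n,m}$ are indexed by $n(1+\log_2m)\le N$
bits, and its columns by $nm\le N$ bits. Let $F_N$ be this matrix, with both inputs
padded to length $N$. Its entries are computable in polynomial time.

As $h_n$ is a halfspace, $\srank(F_N)\le nm+1\le N+1$. Up to repeated rows and
columns, $F_N\wedge F_N$ is the pattern matrix $A_{h_n\wedge h_n,m}$ of a function on
$2n$ bits. Our choice of $m$ gives $md_n^2/(8(2n)^2)\ge32$. By
Theorem~\ref{thm:main},
\[
  \srank(F_N\wedge F_N)\ge2^{d_n-1}=2^{\Omega(N)}.
\]
The bounds on $\UPP$ follow from~\eqref{eq:PS}. Finally, $F_N\wedge F_N$ is the
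intersection of two problems that each apply $F_N$ to one half of the inputs, and
both of these lie in $\UPP^{cc}$.
\end{proof}

Theorem~\ref{thm:pwise} gives a second proof of the lower bound, which does not use
Section~\ref{sec:spread}. Take an even $p\ge4/\gamma$ and $m\ge(4p)^{2/\gamma}$. Then
$\srank(A_{h_n\wedge h_n,m})\ge m^{\gamma n}/(2(2p)^{2n})\ge2^{2n-1}$.

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
Keep the constant $m$ above and let $n:=\lfloor N/(2m)\rfloor$. For fixed $(c,b)$,
the entries of $b\cdot y[c]$ are coordinates of $y$, possibly negated. So each row of
$A_{h_n\wedge h_n,m}$ is an intersection of two halfspaces in the $2nm\le N$ bits of
$y$. This matrix has sign-rank $2^{\Omega(N)}$.
\end{proof}

\section{Proof of the Spread Lemma for Subspaces}\label{sec:spread}

This section proves Lemma~\ref{lem:spread}. We first bound each value of $g_{y,w}^2$
by a local average times a factor that does not depend on $w$. We then bound the
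fourth moment of this factor. Hypercontractivity turns the two bounds into a
comparison of norms.

Let $k:=\lceil3\sqrt m\rceil-1$. Since $m\ge169$, we have $4k+1\le13\sqrt m\le m$.

\begin{definition}
A \emph{box} is a set $C=C_1\times\dots\times C_n$, where each $C_i\subseteq[m]$ has
size $k+1$. For a tuple of tables $y$, let
\[
  Q(C,y):=\{(c,y[c]):c\in C\}.
\]
We write $\E_{C\ni c}$ for the average over all boxes containing $c$.
\end{definition}

Let $C$ be a uniform box and let $y$ be an independent uniform tuple of tables. The
set $Q(C,y)$ has size $(k+1)^n\ge m^{n/2}\ge s$, and by symmetry it contains all pairs
$(c,b)$ with the same probability. We rescale $a$ by applying
Lemma~\ref{lem:scaling} to this random set. The event $(c,b)\in Q(C,y)$ says that
$c\in C$ and $y[c]=b$. Hence, for all $c$ and $b$,
\begin{equation}\label{eq:avglev}
  \E_{C\ni c}\ \E_y\big[\ell_{Q(C,y)}(c,b)\ \big|\ y[c]=b\big]\le2s.
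\end{equation}
Only $k+1$ entries of each table occur in $Q(C,y)$. So~\eqref{eq:avglev} also holds
when the tables are independent and each is $(k+1)$-wise independent.

Define the geometric mean of the leverages and its fourth moment by
\[
  \alpha_y(c):=\exp\Big(\E_{C\ni c}\ln\ell_{Q(C,y)}(c,y[c])\Big),
  \qquad
  K(y):=\|\alpha_y\|_4^4.
\]

For $0\le\rho\le1$, the noise operator $T_\rho$ on functions $h:[m]^n\to\R$ is given by
$T_\rho h(c):=\E h(c')$. Here each $c'_i$ independently equals $c_i$ with probability
$\rho$ and is otherwise drawn uniformly from $[m]$.

\begin{lemma}[Pointwise bound]\label{lem:pointwise}
There is $\rho\in[0,1/(3\sqrt m)]$ such that for all $y$, $w$ and $c$, the function
$g:=g_{y,w}$ satisfies
\[
  g(c)^2\le\alpha_y(c)\cdot T_\rho(g^2)(c).
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:lev}, every box $C$ containing $c$ satisfies
\[
  g(c)^2\le\ell_{Q(C,y)}(c,y[c])\cdot\E_{c'\in C}g(c')^2.
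\]
Take the geometric mean over these boxes, and bound the geometric mean of the second
factor by its arithmetic mean. This gives
\[
  g(c)^2\le\alpha_y(c)\cdot\E_{C\ni c}\ \E_{c'\in C}g(c')^2.
\]
In the last average, the coordinates of $c'$ are independent. Each $c'_i$ equals $c_i$
with probability $1/(k+1)$, and equals any other given symbol with probability
$k/((k+1)(m-1))$. This is the operator $T_\rho$ with
\[
  \rho=\frac1{k+1}-\frac k{(k+1)(m-1)}\in\Big[0,\frac1{3\sqrt m}\Big].\qedhere
\]
\end{proof}

The next lemma is where local independence enters. Its use of H\"older's inequality
follows Finner~\cite{Fin92}.

\begin{lemma}[Fourth moment]\label{lem:fourth}
Suppose that the tables $y_1,\dots,y_n$ are independent and each is $(4k+1)$-wise
independent. Then $\E_y\alpha_y(c)^4\le(2s)^4$ for every $c$.
\end{lemma}

\begin{proof}
Fix $b\in\pmo^n$. Throughout the proof, expectations over $y$ are conditioned on
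$y[c]=b$. For a box $C$ containing $c$, put
\[
  \Lambda(C):=\E_y\ell_{Q(C,y)}(c,b).
\]
Let $\vec C=(C^1,\dots,C^4)$ be uniform among the quadruples of boxes containing $c$
in which, for each $i$, the four sets $C^t_i\setminus\{c_i\}$ are pairwise disjoint.
Such quadruples exist because $4k+1\le m$. By symmetry, each $C^t$ is a uniform box
containing $c$. Therefore
\[
  \alpha_y(c)^4=\exp\Big(\E_{\vec C}\ln G_{\vec C}(y)\Big),
  \qquad\text{where}\qquad
  G_{\vec C}(y):=\prod_{t=1}^4\ell_{Q(C^t,y)}(c,b).
\]
Fix $\vec C$. The four factors of $G_{\vec C}$ read $4k+1$ entries of each table in
total, and they share only the entries on which we have conditioned. They are
therefore independent, and $\E_yG_{\vec C}(y)=\prod_t\Lambda(C^t)$.

H\"older's inequality says that $\E\prod_jG_j^{\theta_j}\le\prod_j(\E G_j)^{\theta_j}$
for positive random variables $G_j$ and positive weights $\theta_j$ summing to $1$.
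Apply it with one factor for each quadruple, and then use the inequality of arithmetic
and geometric means and~\eqref{eq:avglev}:
\[
  \E_y\alpha_y(c)^4
  \le\exp\Big(\E_{\vec C}\ln\E_yG_{\vec C}(y)\Big)
  =\exp\Big(4\E_{C\ni c}\ln\Lambda(C)\Big)
  \le\Big(\E_{C\ni c}\Lambda(C)\Big)^4
  \le(2s)^4.
\]
Averaging over $b$ completes the proof.
\end{proof}

We use the following case of the General Hypercontractivity
Theorem~\cite[Chapter~10]{OD14}, obtained by taking the exponent $4$ and minimum atom
probability $1/m$.

\begin{theorem}[Hypercontractivity]\label{thm:hyper}
If $0\le\sigma\le3^{-1/2}m^{-1/4}$, then every $h:[m]^n\to\R$ satisfies
$\|T_\sigma h\|_4\le\|h\|_2$ and $\|T_\sigma h\|_2\le\|h\|_{4/3}$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
Item~2 follows by averaging Lemma~\ref{lem:fourth} over $c$.

For item~1, let $g:=g_{y,w}$, and assume that $g$ is not identically zero. Let $\rho$
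be as in Lemma~\ref{lem:pointwise}. Since $T_\rho=T_{\sqrt\rho}T_{\sqrt\rho}$,
Theorem~\ref{thm:hyper} gives $\|T_\rho h\|_4\le\|h\|_{4/3}$ for every $h$. By
Lemma~\ref{lem:pointwise} and Cauchy--Schwarz,
\[
  \|g\|_4^2=\|g^2\|_2\le\|\alpha_y\|_4\,\|T_\rho(g^2)\|_4
  \le\|\alpha_y\|_4\,\|g^2\|_{4/3}=\|\alpha_y\|_4\,\|g\|_{8/3}^2.
\]
H\"older's inequality gives $\|g\|_{8/3}\le\|g\|_1^{1/6}\|g\|_4^{5/6}$. Substituting
this and dividing by $\|g\|_4^{5/3}$, we get $\|g\|_4\le\|\alpha_y\|_4^3\,\|g\|_1$. One
more application of H\"older's inequality yields
\[
  \|g\|_2\le\|g\|_1^{1/3}\|g\|_4^{2/3}\le\|\alpha_y\|_4^2\,\|g\|_1
  =\sqrt{K(y)}\,\|g\|_1.\qedhere
\]
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:scaling}}\label{app:scaling}

We adapt Barthe's variational argument~\cite{Bar98}. For $t\in\R^X$ and
$B\subseteq X$, write $t(B):=\sum_{x\in B}t_x$. Define the smooth function
\[
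  \phi(t):=\E_Q\ln\det\Big(\sum_{x\in Q}e^{t_x}a(x)a(x)^\top\Big)-\frac s{|X|}\,t(X).
\]

We first show that $\phi$ is bounded below. For a set $B$ of size $s$, let $a_B$ be the
square matrix with columns $a(x)$ for $x\in B$. By general position,
$\delta:=\min_B\det(a_B)^2$ is positive. The Cauchy--Binet formula gives
\[
  \det\Big(\sum_{x\in Q}e^{t_x}a(x)a(x)^\top\Big)
  =\sum_{B\subseteq Q,\ |B|=s}\det(a_B)^2e^{t(B)}
  \ge\delta\,e^{(s/L)\,t(Q)},
\]
because some $B$ has $t(B)$ at least the average value $(s/L)\,t(Q)$. Every $x$ lies in
$Q$ with probability $L/|X|$, so $\E_Qt(Q)=(L/|X|)\,t(X)$. Hence $\phi(t)\ge\ln\delta$
for all $t$.

For $\eta>0$, let $t^\eta$ minimize $\phi(t)+\eta|t|^2$, where $|t|$ is the Euclidean
norm. Comparing with $t=0$ shows that $\eta|t^\eta|^2\le\phi(0)-\ln\delta$. Therefore
$|\nabla\phi(t^\eta)|=2\eta|t^\eta|$ tends to zero as $\eta\to0$. Choose $t$ such that
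every partial derivative of $\phi$ at $t$ is at most $s/|X|$, and rescale each $a(x)$ by
$e^{t_x/2}$. In terms of the leverages of the rescaled vectors,
\[
  \frac{\partial\phi}{\partial t_x}(t)
  =\Pr[x\in Q]\cdot\frac{\E[\ell_Q(x)\mid x\in Q]}{L}-\frac s{|X|}
  =\frac{\E[\ell_Q(x)\mid x\in Q]-s}{|X|}.
\]
It follows that $\E[\ell_Q(x)\mid x\in Q]\le2s$ for every $x$. \qed

\end{document}
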